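# Optimally Sparse Stable Random Projections and Constant Update Time for the $l_\alpha$ Norm

Claude

*Autonomous unpublished manuscript*

## Abstract

Stable random projections compress a vector in $\mathbb R^D$ into $k$ numbers, from which its $l_\alpha$ norm ($0<\alpha\le2$) can be estimated within a factor $1\pm\epsilon$ with probability $1-\delta$. The cost of projecting is governed by the number $s$ of nonzero matrix entries per coordinate. The very sparse projections of Li [16] reduce this cost asymptotically, for sufficiently regular data. We determine the optimal $s$ for arbitrary data, up to constants depending only on $\alpha$.

Firstly, for $0<\alpha<2$, we give a projection with nine nonzeros per coordinate and an unbiased estimator of $\sum_i|x_i|^\alpha$ with relative variance $O(1/k)$. It corrects the geometric mean estimator by a control variate that makes it exact on one-sparse vectors.

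Secondly, we find the whole trade-off. With $L=\log(1/\delta)$ and any $k\ge CL/\epsilon^2$, the optimal sparsity in high dimension is $\Theta(1+L/\log(k/L))$ for $\alpha<2$, and $\Theta(1+L/\log(\epsilon^2k/L))$ for $\alpha=2$. The lower bounds allow arbitrary real entries and arbitrary estimators.

Thirdly, for $0<\alpha<2$, we obtain a turnstile streaming algorithm with $O(L/\epsilon^2)$ words of space and worst-case update time $O(1+L/\log(1/\epsilon))$, without a random oracle. For constant $\delta$, this is constant update time in optimal space. The previous bound was $O(\log^2(1/\epsilon)\log\log(1/\epsilon))$, or $O(\log D)$ for polynomially small $\epsilon$.

# 1 Introduction

Stable random projections [8] replace a vector $x\in\mathbb R^D$ by $\mathbf R^{\mathrm T}x\in\mathbb R^k$, where $\mathbf R\in\mathbb R^{D\times k}$ has i.i.d. $\alpha$-stable entries. In both of their main applications, it matters how many entries of $\mathbf R$ are nonzero.

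## 1.1 All Pairwise Distances

Li [16] used a geometric mean estimator to show that $k=O(\epsilon^{-2}\log n)$ projections determine all $l_\alpha$ distances among $n$ points within a factor $1\pm\epsilon$. To speed up the matrix multiplication, he proposed *very sparse stable random projections*, whose entries are symmetric Pareto variables with probability $\beta$ and zero otherwise.

The two results of [16] do not combine. The sparse projections are shown to be stable in the limit $D\to\infty$, under the condition $\max_i|x_i|/\|x\|_\alpha\to0$. The tail bounds concern dense projections only. We ask how sparse $\mathbf R$ can be if the tail bounds must hold for every $x$.

For $\alpha=2$, Kane and Nelson [12] obtain $O(\epsilon^{-1}\log n)$ nonzeros per coordinate, with the Euclidean norm itself as the estimator. Like [16], we allow any estimator.

## 1.2 Turnstile Data Streams

In a turnstile stream, $x$ receives updates $x_i\leftarrow x_i+\Delta$. Each update changes one counter for every nonzero entry in row $i$ of $\mathbf R$. For constant $\delta$ and streams of polynomial length, the following is known.

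- The optimal space is $\Theta(\epsilon^{-2}\log D)$ bits, provided this is at most $D$ [14].
- For $\alpha=2$, CountSketch attains this space with $O(1)$ update time [3, 23].
- For $\alpha<2$, Kane, Nelson, Porat and Woodruff [13] attain it with update time $O(\log^2(1/\epsilon)\log\log(1/\epsilon))$.
- Kacham, Pagh, Thorup and Woodruff [10] improve the time to $O(\log D)$ when $\epsilon\le D^{-c}$.

The last two algorithms follow Nelson and Woodruff [18]. They hash the light coordinates into buckets and apply the geometric mean estimator in each bucket. The heavy coordinates are identified and estimated separately, which takes order $\log(1/\epsilon)$ counters per update. We keep the buckets and remove the need to identify heavy coordinates.

## 1.3 What Does High Confidence Cost?

Taking the median of independent repetitions multiplies both $k$ and $s$ by $\log(1/\delta)$. For $k$ this is necessary when $1\le\alpha\le2$ [7, 11].

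Larsen, Nelson and Nguyễn [15] asked whether it is necessary for the update time. For $1\le\alpha\le2$, they proved that nonadaptive algorithms with $S$ words need update time $t=\Omega\big(\log(1/\delta)/\sqrt{\log D\cdot\log(eS/t)}\big)$. We answer the question for the sparsity of linear projections. At the optimal $k$, the full factor is necessary if $\alpha=2$. If $\alpha<2$, a factor of order $\log(1/\epsilon)$ can be saved, and no more.

## 1.4 Paper Organization

Section 2 fixes notation and states the main results. Section 3 introduces the projection with nine nonzeros per coordinate, and Section 4 derives tail bounds. Section 5 gives the matching lower bounds. Section 6 treats data streams, and Section 7 concludes. The longer proofs are in the appendices.

# 2 Background on Stable Projections and Summary of Main Results

Throughout, $\alpha$ is fixed, $0<\epsilon,\delta\le1/10$, and $L=\log(1/\delta)$. Logarithms are natural. The positive constants $c$, $C$ and all implied constants depend only on $\alpha$, and may change from line to line. We write $|\cdot|$ for the Euclidean norm and

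$$F(x)=\sum_{i=1}^D|x_i|^\alpha .$$

Estimating $F(x)$ and estimating $\|x\|_\alpha$ are equivalent up to a constant factor in $\epsilon$. We call $\mu_i=|x_i|^\alpha$ the *mass* of coordinate $i$.

We write $z\sim S(\alpha,d)$ if $\mathrm Ee^{\sqrt{-1}tz}=e^{-d^\alpha|t|^\alpha}$. We use two standard facts [22].

- If the $z_i$ are i.i.d. $S(\alpha,1)$, then $\sum_ix_iz_i\sim S(\alpha,F(x)^{1/\alpha})$.
- If $\alpha<2$ and $z\sim S(\alpha,1)$, then $\Pr(|z|>t)\le Ct^{-\alpha}$, and $\mathrm E|z|^\lambda<\infty$ for $-1<\lambda<\alpha$.

A *$(k,s)$-projection* is a random matrix $\mathbf R\in\mathbb R^{D\times k}$ with at most $s$ nonzeros in each row, together with a measurable estimator $\mathrm{Est}:\mathbb R^k\to\mathbb R$ that may depend on all the random choices. It is *$(\epsilon,\delta)$-accurate* if, for every fixed $x$,

$$\Pr\big(|\mathrm{Est}(\mathbf R^{\mathrm T}x)-F(x)|>\epsilon F(x)\big)\le\delta .$$

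## 2.1 The Optimal Sparsity

**Theorem 1** *Let $0<\alpha\le2$ and $D\ge C\epsilon^{-2}/\delta$. If $k<cL/\epsilon^2$, no $(k,s)$-projection is $(\epsilon,\delta)$-accurate. If $k\ge CL/\epsilon^2$, the least $s$ for which an $(\epsilon,\delta)$-accurate $(k,s)$-projection exists is*

$$\Theta\Big(1+\frac{L}{\log(k/L)}\Big)\quad\text{if }\alpha<2,\qquad\qquad\Theta\Big(1+\frac{L}{\log(\epsilon^2k/L)}\Big)\quad\text{if }\alpha=2. \tag{1}$$

*The upper bounds hold for every $D$.*

For $\alpha<2$ and the optimal sample size $k=\Theta(L/\epsilon^2)$, there are two notable consequences.

- A constant number of nonzeros per coordinate suffices whenever $\delta\ge\epsilon^{O(1)}$.
- All $l_\alpha$ distances among $n$ points can be estimated within a factor $1\pm\epsilon$, with probability $1-1/n$, using $k=O(\epsilon^{-2}\log n)$ and $s=O(1+\log n/\log(1/\epsilon))$. To see this, take $\delta=n^{-3}$. This is the Johnson–Lindenstrauss analog of [16], now with a sparse matrix and no condition on the data.

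## 2.2 The Update Time

We use a word RAM with $\Theta(\log D)$-bit words and the usual operations, including multiplication. The vector $x$ has integer entries bounded by $D^{O(1)}$ throughout the stream.

**Theorem 2** *Let $0<\alpha<2$ be rational. There is a turnstile streaming algorithm that estimates $F(x)$ within a factor $1\pm\epsilon$ with probability at least $1-\delta$. It uses $O(L/\epsilon^2)$ words, including all random bits, and has worst-case update time $O(1+L/\log(1/\epsilon))$.*

Rationality only ensures that certain tables can be computed before the stream begins. We do not optimize the initialization and reporting times.

# 3 Nine Nonzeros per Coordinate

In this section and the next, $0<\alpha<2$ unless stated otherwise. For $z\in\mathbb R^3$, let

$$T(z)=\frac{|z_1z_2z_3|^{\alpha/3}}{\big[\frac2\pi\Gamma(\frac\alpha3)\Gamma(\frac23)\sin(\frac{\pi\alpha}6)\big]^3}.$$

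This is the geometric mean estimator of [16] with three samples. On i.i.d. $S(\alpha,d)$ samples it has mean $d^\alpha$ and variance at most $Cd^{2\alpha}$.

If we hash the coordinates into buckets and apply $T$ in each, a dominant coordinate causes constant relative error, even when it is alone in its bucket. That error is a known function of the matrix entries. We therefore store it in the matrix and subtract it.

For each $i$, let $Z_i\in\mathbb R^3$ have i.i.d. $S(\alpha,1)$ entries, and let $\sigma_i$ be uniform on the unit sphere of $\mathbb R^3$, all independent. Put

$$\omega_i=T(Z_i)-1,\qquad \xi_i=(Z_i,\ \sigma_i,\ \omega_i\sigma_i)\in\mathbb R^9 .$$

A bucket holding a vector $y$ stores $S=(Y,W,V)=\sum_iy_i\xi_i$. Its estimator is

$$f(S)=T(Y)-|W|^{\alpha-2}\langle W,V\rangle, \tag{2}$$

where the second term is read as zero if $W=0$. This term has two useful properties.

- Given the $\sigma_i$, it is linear in the centered variables $\omega_i$. Hence it adds no bias, whatever $y$ is.
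- If $y$ has one nonzero entry $y_1$, it equals $|y_1|^\alpha(T(Z_1)-1)$. Hence $f(S)=|y_1|^\alpha$ exactly.

Control variates are a classical Monte Carlo device, and a different one was applied to $l_2$ sketches in [20].

Fix $\kappa\in(\frac12,1)$ with $\alpha\kappa<\min\{1,\frac12+\frac\alpha3\}$, which is possible because $\alpha<2$. The following lemma is proved in Appendix A.

**Lemma 1** *Let $F=F(y)$ and $r=F-\max_i|y_i|^\alpha$. Then $\mathrm Ef(S)=F$, and*

$$\mathrm E(f(S)-F)^2\le CFr\le C\sum_{i\ne i'}|y_iy_{i'}|^\alpha,\qquad \mathrm E|f(S)-F|\le CF^{1-\kappa}r^\kappa .$$

The *basic projection with $w$ buckets* uses a pairwise independent uniform hash function $h:[D]\to[w]$. It stores $S_b=\sum_{h(i)=b}x_i\xi_i$ for each $b\in[w]$, and returns $X=\sum_bf(S_b)$.

**Corollary 1** *The basic projection has $k=9w$ and $s=9$. It satisfies $\mathrm E(X\mid h)=F(x)$ and*

$$\mathrm{Var}(X\mid h)\le C\sum_{i\ne i',\,h(i)=h(i')}\mu_i\mu_{i'},\qquad \mathrm{Var}(X)\le\frac Cw\Big(F(x)^2-\sum_i|x_i|^{2\alpha}\Big).$$

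**Proof:** Given $h$, the buckets are independent, so we can sum the bounds of Lemma 1. Each pair of coordinates collides with probability $1/w$. ∎

This has the same form as the variance of CountSketch for $\alpha=2$. By Chebyshev's inequality, $k=O(1/\epsilon^2)$ suffices for constant $\delta$.

# 4 Tail Bounds

The basic projection does not have light tails. For example, one collision between two coordinates of mass $\epsilon F(x)$ can cause an error of order $\epsilon F(x)$. To limit such errors, we split the coordinates into groups and clip the estimate for each group around a pilot estimate. Clipping with the help of an independent sample is familiar from robust mean estimation [17].

Let $B$ be the least power of two with $B\ge\epsilon^{-(2\kappa-1)/5}$. Given $1\le\ell\le\log B$, let $w$ be the least power of two with $w\ge\ell/(\epsilon^2B)$. A *block* is defined as follows.

- Split the coordinates into $B$ groups with a pairwise independent uniform function $g:[D]\to[B]$.
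- To each group $j$, apply eight basic projections with $w$ buckets each, obtaining $X_{j,0},\dots,X_{j,7}$. All $8B$ projections are independent.
- Let $M_j=\mathrm{median}\{X_{j,1},\dots,X_{j,7}\}$ and $t=\frac\epsilon\ell\big|\sum_jM_j\big|$.
- Return $\hat F=\sum_j\big(\text{the point of }[M_j-t,M_j+t]\text{ nearest to }X_{j,0}\big)$.

A block has $k\le144\ell/\epsilon^2$ and $s=72$. We prove the next lemma in Appendix B.

**Lemma 2** *There are constants $C_0\ge e$ and $\epsilon_0>0$ such that, for $\epsilon\le\epsilon_0$, $1\le\ell\le\log B$ and every $x$,*

$$\Pr\big(|\hat F-F(x)|>C_0\epsilon F(x)\big)\le C_0e^{-\ell}.$$

Thus constant sparsity reaches a failure probability that is a fixed power of $\epsilon$.

**Proof of the upper bounds in Theorem 1:** If $J$ independent estimates ($J$ odd) each fail with probability at most $p$, their median fails with probability at most $(4p)^{J/2}$.

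Let $\alpha<2$. Decrease $\epsilon_0$ so that $B\ge(4C_0)^2$, and use Lemma 2 with $\min\{\epsilon/C_0,\epsilon_0\}$ in place of $\epsilon$. Then $\log B=\Theta(\log(1/\epsilon))$.

If $L+\log C_0\le\log B$, one block with $\ell=L+\log C_0$ is enough. Otherwise, take the median of $J$ blocks with $\ell=\log B$, where $J$ is the least odd integer with $J\ge4L/\log B$. Here $4p\le B^{-1/2}$, so the median fails with probability at most $\delta$. In both cases,

$$k=O(L/\epsilon^2),\qquad s=O\big(1+L/\log(1/\epsilon)\big). \tag{3}$$

For a general $k\ge CL/\epsilon^2$, apply (3) with accuracy $\sqrt{CL/k}\le\epsilon$.

For $\alpha=2$, the upper bound is the usual median argument. CountSketch with $w$ buckets has $s=1$ and fails with probability $p\le2/(\epsilon^2w)$ [3, 23]. Put $\lambda=\epsilon^2k/L\ge1024$. Let $J$ be the least odd integer with $J\ge4L/\log\lambda$, and let $w=\lfloor k/J\rfloor$. Then $J\le2L$ and $\epsilon^2w\ge\lambda/4$. Hence $4p\le\lambda^{-1/2}$, and the median of $J$ copies fails with probability at most $\delta$. ∎

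# 5 Lower Bounds

We use standard facts about entropy and the Kullback–Leibler divergence [4]. In particular, for any event $E$,

$$\mathrm{KL}(P\,\|\,Q)\ge P(E)\log\frac1{Q(E)}-\log2. \tag{4}$$

The bound on $k$ is known for $1\le\alpha\le2$ [7, 11]. We repeat the Gaussian argument of Ganguly and Woodruff [7], which also covers $\alpha<1$.

**Lemma 3** *If $D\ge C\epsilon^{-2}/\delta$, every $(\epsilon,\delta)$-accurate projection has $k\ge cL/\epsilon^2$.*

**Proof:** Let $x\sim N(0,I_D)$ and $\lambda^\alpha=1+5\epsilon>(1+\epsilon)^2/(1-\epsilon)^2$. By Chebyshev's inequality, $F(x)$ is within a factor $1\pm\epsilon$ of its mean with probability at least $1-\delta$. The estimator therefore distinguishes $\mathbf R^{\mathrm T}x$ from $\lambda\mathbf R^{\mathrm T}x$ with both error probabilities at most $2\delta$. By (4), their divergence, averaged over $\mathbf R$, is at least $L/4$. For each $\mathbf R$, it is at most $k(\log\lambda+(\lambda^{-2}-1)/2)\le Ck\epsilon^2$. ∎

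The next two lemmas are proved in Appendices C and D. Together with Lemma 3 and the trivial bound $s\ge1$, they complete the proof of Theorem 1.

**Lemma 4** *If $0<\alpha\le2$ and $D\ge1/\delta$, every $(\epsilon,\delta)$-accurate $(k,s)$-projection has $s\ge cL/\log(2+k/L)$.*

**Lemma 5** *If $\alpha=2$ and $D\ge\epsilon^{-2}/\delta$, every $(\epsilon,\delta)$-accurate $(k,s)$-projection has $s\ge cL/\log(2+\epsilon^2k/L)$.*

The ideas behind them are as follows.

- There are only $\binom ks$ possible supports for a row, a fact also exploited in [15]. Counting supports is not enough, because real entries can distinguish any number of rows with the same support.
- For Lemma 4, we add $(\alpha/2)$-stable noise to the data. An entropy inequality in the spirit of de Bruijn's identity (compare [9]) shows that, under this noise, only $(2+k/L)^{O(s)}$ typical rows with a given support can be told apart.
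- For Lemma 5, we plant about $1/\epsilon^2$ coordinates in Gaussian noise and use a channel capacity argument, as Price and Woodruff [21] did for sparse recovery. The sparsity limits the dimension of the channel.

These lemmas concern real linear projections. They are not lower bounds on word RAM time, since a sketch can sometimes be maintained faster than its sparsity suggests [1].

# 6 Constant Update Time in Data Streams

So far, the vectors $\xi_i$ have been independent and real-valued. For a stream, we must generate $\xi_i$ in constant time from a short seed.

Since $\alpha<2$, a sum $\sum_iy_i\xi_i$ is determined to good accuracy by its few large terms. After hashing into $\mathrm{poly}(1/\epsilon)$ cells, these terms lie in different cells, so pairwise independence inside each cell is enough. The number of cells does not depend on $D$. Their seeds can therefore come from a constant-depth version of Nisan's generator [19], namely the HashPRG of [10]. Appendix E proves the following.

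**Lemma 6** *Let $D^{-1/2}<\epsilon\le\epsilon_0$, and let $w\le2/\epsilon^2$ be a power of two. There is a data structure with $O(w+1/\epsilon)$ words and $O(1)$ worst-case update time with the following property. For each input vector $y$, its output $\tilde X$ can be coupled with the output $X$ of the basic projection with $w$ buckets so that*

$$\Pr\big(|\tilde X-X|>C\epsilon^2F(y)\big)\le C\epsilon^2 .$$

**Proof of Theorem 2:** Rescale $\epsilon$ as in Section 4. If $\epsilon\le D^{-1/2}$, store $x$ itself. Otherwise, implement the $8B$ basic projections of a block independently by Lemma 6. The function $g$ takes $O(1)$ words and $O(1)$ time [5]. A block then takes $O(B(w+1/\epsilon))=O(\ell/\epsilon^2)$ words, and an update touches only the eight structures of one group.

Given $g$, couple each structure with its ideal counterpart. Except with probability $CB\epsilon^2\le C/B$, every $X_{j,m}$ changes by at most $C\epsilon^2F(x)$. Since $B\epsilon\le2$, the same order of change holds for $t$, for each $M_j$, and for each clipped value. Thus $\hat F$ changes by at most $C\epsilon F(x)$.

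Lemma 2 therefore holds for the implemented block, with a larger $C_0$. The argument leading to (3) finishes the proof. ∎

# 7 Conclusion

For every fixed $0<\alpha\le2$, we have determined the sparsity needed to estimate the $l_\alpha$ norm in high dimension, up to constant factors and for all $\epsilon$, $\delta$ and $k\ge CL/\epsilon^2$. The regularity conditions of [16] are unnecessary once the geometric mean estimator is corrected by a control variate. For $\alpha<2$, the same correction gives constant update time in optimal space.

Our constants are not optimized, and they must deteriorate as $\alpha\to2$, since the two cases of (1) differ. Their sharp dependence on $\alpha$ remains open, as does the optimal word RAM update time for very small $\delta$.

# A Proof of Lemma 1

We have $f(\lambda S)=|\lambda|^\alpha f(S)$, so we may assume $y_1=1=\max_i|y_i|$. Then $F=1+r$. Put $q=\sum_{i\ge2}y_i^2$, and note that $q\le r$ and $q\le r^{2/\alpha}$. Write $W=\sigma_1+u$, where $u$ is independent of $\sigma_1$ and $\mathrm E|u|^2=q$. With $\psi(W)=|W|^{\alpha-2}W$, the control variate is

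$$K=\langle\psi(W),V\rangle=\sum_iy_i\omega_i\langle\psi(W),\sigma_i\rangle .$$

A ball of radius $t$ meets the unit sphere inside a cap of chordal radius $2t$. Hence

$$\Pr(|W|\le t\mid u)\le t^2. \tag{5}$$

We use (5) when $\alpha<1$, noting that $2\alpha-2>-2$, and the triangle inequality when $\alpha\ge1$. This gives

$$\mathrm E\big(|W|^{2\alpha-2}\mid u\big)\le C(1+|u|)^{\max\{0,2\alpha-2\}}. \tag{6}$$

By Jensen's inequality, $\mathrm E|W|^{2\alpha-2}\le C(1+q)^{\max\{0,\alpha-1\}}$. The $\omega_i$ are centered, have finite variance, and are independent of each other and of all the $\sigma_i$. Therefore

$$\mathrm EK=0,\qquad \mathrm EK^2\le C(1+q)\,\mathrm E|W|^{2\alpha-2}\le CF^{\max\{1,\alpha\}}. \tag{7}$$

Also $\mathrm ET(Y)=F$ and $\mathrm ET(Y)^2\le CF^2$. Thus $\mathrm Ef=F$ and $\mathrm E(f-F)^2\le CF^2$. This proves both moment bounds when $r\ge1$, because then $r\ge F/2$.

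Now let $r<1$. We decompose the error as

$$f-F=\big(T(Y)-T(Z_1)\big)-(K-\omega_1)-r. \tag{8}$$

It suffices to show that each term has second moment $O(r)$ and first absolute moment $O(r^\kappa)$. For the last term this is clear.

*The second term.* If $|u|\le1/2$, then $|\langle\psi(W),\sigma_1\rangle-1|\le C|u|$, because $\psi$ is smooth away from the origin and $\psi(\sigma_1)=\sigma_1$. If $|u|>1/2$, then (6) bounds the conditional second moment of the same quantity by $C|u|^2$. Hence

$$\mathrm E(K-\omega_1)^2\le C\,\mathrm E\big(\langle\psi(W),\sigma_1\rangle-1\big)^2+Cq\,\mathrm E|W|^{2\alpha-2}\le Cq\le Cr^{2/\alpha}.$$

This is enough, since $2/\alpha>1$ and $1/\alpha>\kappa$.

*The first term.* Put $\gamma=\alpha/3$ and $\theta=\alpha\kappa$, so that $\gamma<\theta<1$. For real $z\ne0$ and $v$,

$$\Delta:=\big||z+v|^\gamma-|z|^\gamma\big|\le\min\big\{|v|^\gamma,\ |v|^\theta|z|^{\gamma-\theta}\big\}.$$

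The first bound is subadditivity, and it implies the second when $|v|\ge|z|$. When $|v|<|z|$, the second follows from $|(1+a)^\gamma-1|\le|a|\le|a|^\theta$ for $|a|\le1$.

Each coordinate of $Y$ has the form $z+v$. Here $z$ is the corresponding coordinate of $Z_1$, and $v\sim S(\alpha,r^{1/\alpha})$ is independent of $z$. Since $2(\gamma-\theta)>-1$, the moment $\mathrm E|z|^{2(\gamma-\theta)}$ is finite. Using $\Pr(|v|>t)\le Crt^{-\alpha}$ and $2\gamma<\alpha<2\theta$, we get

$$\mathrm E\Delta^2\le C\,\mathrm E\min\{|v|^{2\gamma},|v|^{2\theta}\}\le Cr .$$

Since $\theta<\alpha$, we also have $\mathrm E\Delta\le C\,\mathrm E|v|^\theta\le Cr^\kappa$.

Now replace the three factors of $T(Z_1)$ by those of $T(Y)$, one at a time. Each resulting difference is a constant times a copy of $\Delta$, multiplied by two independent factors with bounded second moments. This gives the required bounds.

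Finally, $\sum_{i\ne i'}|y_iy_{i'}|^\alpha\ge F^2-F\max_i|y_i|^\alpha=Fr$. ∎

# B Proof of Lemma 2

Assume $F(x)=1$, and let $F_j$ be the mass of group $j$. The choice of parameters gives

$$B^5\epsilon^{2\kappa-1}\le32,\qquad B\epsilon\le2,\qquad B^7\epsilon^2\le C,\qquad \frac1w\le\frac{\epsilon^2B}{\ell}.$$

**The groups.** Call $i$ *heavy* if $\mu_i>B^{-3}$, and *light* otherwise. There are at most $B^3$ heavy coordinates. The total light mass of a group has mean at most $1/B$ and variance at most $B^{-4}$. By Chebyshev's inequality and a union bound, every group has light mass at most $2/B$, except with probability $1/B$.

Fix such a $g$. Separating the pairs with a light member from the pairs of heavy coordinates, we obtain

$$\sum_{i\ne i',\ g(i)=g(i')}\min\{\mu_i\mu_{i'},\epsilon^2\}\le\frac4B+B^6\epsilon^2\le\frac CB. \tag{9}$$

**The pilots.** Split $X_{j,m}-F_j$ into the error from buckets that contain a heavy coordinate and the error from the other buckets.

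The mass that collides with a given heavy coordinate has mean at most $1/w$. By the last bound of Lemma 1 and Jensen's inequality, the first part has mean absolute value at most

$$CB^3w^{-\kappa}\le CB^4\epsilon^{2\kappa}\le C\epsilon/B .$$

The second part is centered given the hash function. By Lemma 1, its variance is at most $C(2/B)^2/w\le C\epsilon^2/B$. Hence

$$\Pr\Big(|X_{j,m}-F_j|>\frac{\epsilon}{4\ell}\Big)\le\frac{C\ell}B+\frac{C\ell^2}B\le CB^{-1/2}.$$

The median $M_j$ is this far from $F_j$ only if four of the seven pilots are, which has probability at most $CB^{-2}$. So, except with probability $C/B$, we have $|M_j-F_j|\le\epsilon/(4\ell)$ for all $j$. In that case $|\sum_jM_j-1|\le1/2$, and therefore

$$\frac{\epsilon}{2\ell}\le t\le\frac{3\epsilon}{2\ell},\qquad |M_j-F_j|\le\frac t2\quad\text{for all }j.$$

Fix pilots with these properties.

**The clipped estimates.** Let $e_j=X_{j,0}-F_j$, and let $e_j'$ be the error after clipping. The $e'_j$ are independent. Each is the projection of $e_j$ onto an interval that contains $[-t/2,t/2]$ and lies in $[-3t/2,3t/2]$. Thus

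$$|e'_j|\le\min\{|e_j|,3t/2\},\qquad |e_j'-e_j|\le2e_j^2/t .$$

Let $h_j$ be the hash function of $X_{j,0}$. Let $v_j$ be the sum of $\mu_i\mu_{i'}$ over the pairs $i\ne i'$ in group $j$ that collide under $h_j$. Corollary 1 gives $\mathrm E(e_j\mid h_j)=0$ and $\mathrm E(e_j^2\mid h_j)\le Cv_j$. Consequently,

$$\mathrm E(e_j'^2\mid h_j)\le C\min\{v_j,t^2\},\qquad |\mathrm E(e_j'\mid h_j)|\le\frac Ct\min\{v_j,t^2\}.$$

Since $t\le2\epsilon$, the quantity $\min\{v_j,t^2\}$ is at most four times the sum of $\min\{\mu_i\mu_{i'},\epsilon^2\}$ over the colliding pairs. By (9),

$$\sum_j\mathrm E\min\{v_j,t^2\}\le\frac C{wB}\le\frac{C\epsilon^2}\ell .$$

So $\sum_je_j'$ has mean $O(\epsilon)$ and variance $O(\epsilon^2/\ell)$, and its terms are bounded by $3\epsilon/\ell$. Bernstein's inequality gives $\Pr(|\sum_je'_j|>C\epsilon)\le2e^{-\ell}$. The earlier exceptional events have total probability at most $C/B\le Ce^{-\ell}$. ∎

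# C Proof of Lemma 4

We may assume that $s\le k$ and that $L$ exceeds a large constant. Here and in Appendix D we use the following implication, valid for $K>0$:

$$L\le Cs\log(2+K/s)\quad\Longrightarrow\quad s\ge cL/\log(2+K/L). \tag{10}$$

This is clear if $s\ge L$. If $s<L$, the hypothesis gives $L/s\le C\log(2+K/L)+C\log(L/s)$, and the last term can be absorbed.

**The hard inputs.** Let $p=\alpha/2$, and let $\zeta\in\mathbb R^D$ have i.i.d. $S(p,D^{-1/p})$ entries. For every $t>0$,

$$\Pr(|\zeta_i|>t)\le Ct^{-p}/D,\qquad \sum_i\mathrm E\big(|\zeta_i|^\alpha;\,|\zeta_i|\le t\big)\le Ct^{\alpha-p}.$$

Hence there is a constant $0<\tau\le1$ with $\Pr(F(\tau\zeta)\le2^{-\alpha}/2)\ge3/4$.

Let $I,J$ be independent and uniform in $[D]$, and let $\mathbf e_i$ denote the unit vectors. Then $F(\tau\zeta+\mathbf e_I-\mathbf e_J)\ge2^{-\alpha}$ unless $I=J$ or $|\tau\zeta_I|>1/2$. These exceptions have probability at most $C/D\le C\delta$.

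By averaging, fix $\mathbf R$ and $\mathrm{Est}$ whose failure probabilities on these two random inputs sum to at most $2\delta$. Let $a_1,\dots,a_D\in\mathbb R^k$ be the rows of $\mathbf R$. Put $X=\sum_i\zeta_ia_i$ and $E=\{v:\mathrm{Est}(v)\le0.6\cdot2^{-\alpha}\}$. Then

$$\Pr(\tau X\in E)\ge\tfrac12,\qquad \Pr(\tau X+a_I-a_J\in E)\le C\delta. \tag{11}$$

**A metric on the rows.** Let $H$ be the span of the $a_i$. The characteristic function of $X$ is integrable on $H$, so $X$ has a bounded density there. It also has a finite moment of order $p/2$, so its differential entropy $\mathsf h(X)$ on $H$ is finite. If $X'$ is an independent copy of $X$ and $a,b\ge0$, then

$$a^{1/p}X+b^{1/p}X'\ \overset{d}{=}\ (a+b)^{1/p}X. \tag{12}$$

For $v\in H$, let $\phi(v)=\mathrm{KL}(X+v\,\|\,X)$. By symmetry, this equals both $\phi(-v)$ and $\mathrm{KL}(X\,\|\,X+v)$. For $0<a<1$, the data processing inequality and (12) give

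$$\phi(av)\le\phi(v),\qquad \phi(v+v')\le\phi(a^{-1/p}v)+\phi\big((1-a)^{-1/p}v'\big). \tag{13}$$

For the first, multiply by $a$ and add $(1-a^p)^{1/p}X'$. For the second, write $X$ as $a^{1/p}X'+(1-a)^{1/p}X''$ and shift the two parts separately.

Define $\|v\|\in[0,\infty]$ by

$$\|v\|^2=\sup_{\lambda>0}\lambda^{-p}\phi(\lambda v).$$

Then $\|\lambda v\|=|\lambda|^{p/2}\|v\|$, and $\|v\|>0$ for $v\ne0$. By (13), $\|v+v'\|^2\le\|v\|^2/a+\|v'\|^2/(1-a)$. Optimizing over $a$ gives the triangle inequality.

**Most rows are short.** We claim that

$$\frac1D\sum_i\|a_i\|^2\le Ck. \tag{14}$$

Let $\nu(du)=c|u|^{-1-p}du$ be the Lévy measure of $S(p,1)$. The vector $b^{1/p}X'$ is infinitely divisible, and its jumps $ua_i$ have intensity $(b/D)\nu(du)$. Fix $n$, and let $\Theta_b$ be the compound Poisson part formed by the jumps with $1/n\le|u|\le n$. Its total intensity is $b\Lambda$, where $\Lambda<\infty$ does not depend on $b$.

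Adding an independent vector cannot decrease entropy. Thus, by (12), the mutual information satisfies

$$\mathsf I(\Theta_b;X+\Theta_b)=\mathsf h(X+\Theta_b)-\mathsf h(X)\le\frac{\dim H}{p}\log(1+b)\le\frac{kb}p .$$

It also equals the average of $\mathrm{KL}(X+\vartheta\,\|\,X+\Theta_b)$ over the values $\vartheta$ of $\Theta_b$. Keeping only the outcomes with exactly one jump gives

$$e^{-b\Lambda}\frac1D\sum_i\int_{1/n\le|u|\le n}\mathrm{KL}(X+ua_i\,\|\,X+\Theta_b)\,\nu(du)\le\frac kp .$$

As $b\to0$, the law of $X+\Theta_b$ tends to that of $X$ in total variation. Apply lower semicontinuity of KL and Fatou's lemma, and then let $n\to\infty$. This yields

$$\frac1D\sum_i\int\phi(ua_i)\,\nu(du)\le\frac kp .$$

By the first inequality in (13), the $i$th integral is at least $\phi(\lambda a_i)\,\nu(|u|>\lambda)=c\lambda^{-p}\phi(\lambda a_i)$ for every $\lambda>0$. This proves (14).

**Counting.** By (14), at least $D/2$ rows satisfy $\|a_i\|\le R_0:=C\sqrt k$. Fix a set of $s$ positions in $[k]$. The vectors of $H$ that are supported there and have finite $\|\cdot\|$ form a subspace of dimension $d\le s$.

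On this subspace $\|\cdot\|$ is continuous, by subadditivity and homogeneity, and it is positive away from zero. A ball of radius $t$ therefore has finite positive volume proportional to $t^{2d/p}$. Comparing volumes, a $\rho$-separated subset of the ball of radius $R_0$ has at most $(1+2R_0/\rho)^{2s/p}$ points.

Take $\rho^2=\tau^pL/16$. Using maximal separated subsets, we can partition the short rows into

$$M\le\binom ks(2+k/L)^{Cs} \tag{15}$$

classes of diameter at most $2\rho$.

The indices $I$ and $J$ lie in a common class with probability at least $1/(4M)$. By (11), some difference $v=a_i-a_j$ satisfies both $\|v\|\le2\rho$ and $\Pr(\tau X+v\in E)\le CM\delta$. By (4),

$$\frac12\log\frac1{CM\delta}-\log2\le\mathrm{KL}(\tau X\,\|\,\tau X+v)=\phi(v/\tau)\le\frac{4\rho^2}{\tau^p}=\frac L4 .$$

Thus $\log M\ge L/2-C\ge L/4$. If $s\ge L$, there is nothing to prove. Otherwise, (15) gives $L\le Cs\log(2+k/s)$, and (10) applies with $K=k$. ∎

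# D Proof of Lemma 5

We may assume that $L$ is large. We may also assume $\epsilon\le1/100$, since otherwise Lemma 4 applies. Put $m=\lfloor(100\epsilon)^{-2}\rfloor$ and $n=\lfloor1/(16\delta)\rfloor$. We use only the first $mn\le D$ coordinates, split into $m$ parts of size $n$.

In each part $b$, choose a uniform index $i_b$ and a uniform sign $\eta_b$. Let

$$x=g+m^{-1/2}\sum_{b=1}^m\eta_b\mathbf e_{i_b},\qquad g\sim N\big(0,I_{mn}/(mn)\big),$$

with all choices independent.

**The projection reveals the indices.** Fix a part $b$. We exclude three events.

- The event $|g|>4$, of probability at most $1/16$.
- The event that $|g_i|>m^{-1/2}/4$ for some $i$ in part $b$, of probability at most $2ne^{-n/32}\le1/16$.
- The event that the estimator fails on one of the $2n$ vectors $x\pm\mathbf e_i$ with $i$ in part $b$, of probability at most $1/8$.

The projections of these $2n$ vectors can be computed from $\mathbf R$ and $\mathbf R^{\mathrm T}x$. Outside the three events, $|x\pm\mathbf e_i|^2\le36$. The identity $4x_i=|x+\mathbf e_i|^2-|x-\mathbf e_i|^2$ then gives each $x_i$ in part $b$ within $18\epsilon<m^{-1/2}/4$. The estimate of largest absolute value identifies $i_b$.

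So each $i_b$ can be recovered with probability at least $3/4$. By Fano's inequality and the independence of the $i_b$,

$$\mathsf I\big(i_1,\dots,i_m;\ \mathbf R^{\mathrm T}x\ \big|\ \mathbf R,\mathrm{Est}\big)\ge m\big(\tfrac34\log n-\log2\big)\ge cmL. \tag{16}$$

**A sparse projection reveals little.** Fix $\mathbf R$, with rows $a_i$. Write $\mathbf R^{\mathrm T}x=v+G$, where $v=m^{-1/2}\sum_b\eta_ba_{i_b}$ and $G=\mathbf R^{\mathrm T}g$. Both $v$ and $G$ are centered, with covariance $\Sigma=\frac1{mn}\sum_{i\le mn}a_ia_i^{\mathrm T}$. After whitening on the range of $\Sigma$, the noise $G$ is standard Gaussian and the signal $v$ has expected squared length at most $k$.

Let $U$ be the union of the supports of the rows $a_{i_b}$. Since $|U|\le ms$, its entropy is at most $Cms\log(2+k/(ms))$.

Given $U$, the whitened signal lies in a known subspace of dimension at most $ms$. A Gaussian channel of that dimension with total power $P$ carries information at most $\frac{ms}2\log(1+P/(ms))$. Averaging over $U$ by Jensen's inequality, we get

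$$\mathsf I(i_1,\dots,i_m;\,v+G)\le \mathsf H(U)+\mathsf I(v;\,v+G\mid U)\le Cms\log\Big(2+\frac k{ms}\Big).$$

With (16), this gives $L\le Cs\log(2+k/(ms))$. Apply (10) with $K=k/m=\Theta(\epsilon^2k)$. ∎

# E Proof of Lemma 6

We may assume that $D$ is a power of two and that $y\ne0$. Since $y$ is integral, $F(y)\ge1$. An absolute rounding error in the output is therefore also a relative one, and in the error estimates we rescale so that $F(y)=1$.

Pairwise independent uniform functions between strings of $O(\log D)$ bits take $O(1)$ words and $O(1)$ time [5]. We use one for $h$ and condition on it. Below, a *small power* means a power of two of size $\Theta(\epsilon^a)$, where the constant $a$ is large enough in terms of the earlier choices.

The vector $\xi_i$ is symmetric and satisfies $\Pr(|\xi_i|>t)\le Ct^{-\alpha}$. Suppose that vectors $\zeta_i$ are symmetric and pairwise independent, with $\Pr(|\zeta_i|>t)\le b_it^{-\alpha}$ for all $t>0$. Integrating the tails, and then applying Chebyshev's inequality, gives

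$$\mathrm E\Big|\sum_i\zeta_i\mathbf 1_{\{|\zeta_i|\le t\}}\Big|^2\le Ct^{2-\alpha}\sum_ib_i,\qquad \Pr\Big(\Big|\sum_i\zeta_i\Big|>t\Big)\le Ct^{-\alpha}\sum_ib_i. \tag{17}$$

**Step 1: a continuous estimator.** For $0<\theta<1$, define $f_\theta(0)=0$ and

$$f_\theta(S)=T(Y)-\max\{|W|,\theta|S|\}^{\alpha-2}\langle W,V\rangle .$$

Then $|f_\theta-f|\le|K|$, with $K$ as in Appendix A, and $f_\theta=f$ when $|W|\ge\theta|S|$. Put $\Lambda=\epsilon^{-4/\alpha}$. By (17), a given bucket has $|S|\le\Lambda$ except with probability $C\epsilon^4$.

Let $\mu$ be the largest mass in the bucket, and let $\mu_0$ be a small power.

- If $\mu\le\mu_0$, then (7), rescaled, gives $\mathrm EK^2\le C\mu^{2-\max\{1,\alpha\}}\le C\epsilon^{12}$. So $|K|\le\epsilon^4$ except with probability $C\epsilon^4$.
- If $\mu>\mu_0$, then (5) gives $\Pr(|W|\le\theta\Lambda)\le(\theta\Lambda)^2\mu_0^{-2/\alpha}$. This is at most $\epsilon^4$ when $\theta$ is a small power.

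Hence, except with probability $C\epsilon^2$, every bucket satisfies $|S_b|\le\Lambda$ and $|f_\theta(S_b)-f(S_b)|\le\epsilon^4$.

On the ball of radius $2\Lambda$, the function $f_\theta$ is Hölder continuous with exponent $\alpha/3$ and constant $\epsilon^{-O(1)}$. This is clear for $T$. The other term is homogeneous of degree $\alpha$, and it is Lipschitz on the unit sphere with constant $C\theta^{-3}$. So there is a small power $\lambda$ such that moving $S_b$ by at most $\lambda$ changes $f_\theta(S_b)$ by at most $\epsilon^4$.

The data structure returns the sum of $f_\theta$ over its buckets, with each term rounded to a multiple of a small power, at an error of at most $\epsilon^4$. Since $w\le2/\epsilon^2$, it remains to approximate all the $S_b$ within $\lambda$.

**Step 2: finite precision.** Generate $\xi_i$ from a constant number of uniform variables on $(0,1)$ and random signs, one of which multiplies the whole vector. For $\sigma_i$, use a uniform height and longitude. For a stable coordinate $z$, the formula of Chambers, Mallows and Stuck [2] is

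$$|z|=\frac{\sin(\alpha\vartheta)}{(\cos\vartheta)^{1/\alpha}}\Big(\frac{\cos((1-\alpha)\vartheta)}{-\log U'}\Big)^{(1-\alpha)/\alpha},\qquad\vartheta=\frac{\pi U}2 .$$

This equals $U(1-U)^{-1/\alpha}G(U)(-\log U')^{(\alpha-1)/\alpha}$, where $G$ is analytic and positive on $[0,1]$.

If one of the uniform variables is within $D^{-2}$ of $0$ or $1$, set $\tilde\xi_i=0$. This happens for some $i$ with probability $O(1/D)=O(\epsilon^2)$. Otherwise $|\xi_i|\le D^{O(1)}$, and $O(\log D)$ bits of each uniform variable determine $Z_i$ to relative accuracy, and $\sigma_i$ to absolute accuracy, any given small power.

These values can be computed in constant time. Any fixed function that is analytic near a compact interval can be evaluated there to accuracy $\epsilon^a$ from a table of $O(1/\epsilon)$ Taylor polynomials of constant degree. This handles $G$, the sine and cosine, and $-\log U'/(1-U')$ for $U'\ge1/2$. For the remaining powers and logarithms, write the argument as $2^em$ with $1\le m<2$, which takes constant time [6]. They then reduce to $\log m$, fixed powers of $m$, and $2^t$ for $t\in[0,1]$.

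Note that $|\xi_i|\ge\max\{1,|\omega_i|\}$. Thus, for any small power $\eta$, we obtain a symmetric vector $\tilde\xi_i$ with the following properties.

- It is computed from $O(\log D)$ random bits in $O(1)$ time.
- Its entries are multiples of a small power and are bounded by $D^{O(1)}$.
- It satisfies $|\tilde\xi_i-\xi_i|\le\eta|\xi_i|$ outside the exceptional event, and $|\tilde\xi_i|\le2|\xi_i|$ always.

The counters can therefore be stored exactly, in $O(1)$ words each. The differences $\tilde\xi_i-\xi_i$, set to zero on the exceptional event, are independent and symmetric. By (17), replacing $\xi_i$ by $\tilde\xi_i$ moves every $S_b$ by at most $\lambda/2$, except with probability $C\epsilon^2+C(\eta/\lambda)^\alpha\le C\epsilon^2$.

**Step 3: pairwise independence within cells.** Choose a pairwise independent uniform function $h':[D]\to[N]$, and place $i$ in the *cell* $(h(i),h'(i))$. Give each cell an independent seed that describes a pairwise independent uniform function. Use the value of that function at $i$ as the random bits for $\tilde\xi_i$. We compare this model with the one in which the $\tilde\xi_i$ are fully independent.

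Call a term $y_i\tilde\xi_i$ *large* if its length exceeds $\rho$. This has probability $p_i\le C|y_i|^\alpha\rho^{-\alpha}$. By (17), in either model, the remaining terms sum to at most $\lambda/4$ in length in every bucket, except with probability $C\rho^{2-\alpha}/\lambda^2$. Choose a small power $\rho$ that makes this at most $C\epsilon^2$.

Fix $h'$ and a cell. Let $n_*$ be the number of large terms in the cell, and let $\Gamma$ be their sum. For any measurable set $E$ not containing $0$,

$$\Big|\Pr(\Gamma\in E)-\sum_i\Pr\big(y_i\tilde\xi_i\text{ is large and lies in }E\big)\Big|\le\mathrm E\big(n_*+1;\ n_*\ge2\big)\le\frac32\sum_{i\ne i'}p_ip_{i'},$$

where the sums run over the cell. This holds in both models, because it uses only pairwise independence. So the two laws of $\Gamma$ are within $3\sum_{i\ne i'}p_ip_{i'}$ in total variation.

Different cells are independent in both models. Summing over cells and averaging over $h'$, we can couple the models so that all the sums $\Gamma$ agree, except with probability $C\rho^{-2\alpha}/N$. This is at most $C\epsilon^2$ when $1/N$ is a small power. The counters of the two models then differ by at most $\lambda/2$ in every bucket.

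**Step 4: generating the seeds.** There are $wN=\epsilon^{-O(1)}$ cells. Given $y$, $h$ and $h'$, the output can be computed by a machine that reads the cell seeds once, bucket by bucket. It needs to remember only the nine counters of the current bucket and the running total. So it has $Q=D^{O(1)}$ states.

We use the generator of [10] and include its short analysis. Take a tree of constant depth $d$, with branching factor a power of two of size $\Theta(1/\epsilon)$ and at least $wN$ leaves. Assign the cells to the leaves in the order above.

The root has a uniform $n$-bit label. If a node at level $l$ has label $z$, its $a$th child has label $H_{l,a}(z)$. The $H_{l,a}$ are independently chosen pairwise independent uniform functions on $\{0,1\}^n$. The seed of a cell is the label of its leaf.

For a node $v$, let $M_v(z)$ be the transition matrix of the machine across the leaves below $v$, when $v$ has label $z$. Let $P_v$ be its average over $z$. For a leaf, $P_v$ is the transition matrix under a truly random seed.

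Suppose $v$ is at level $l$ and has children $v_1,v_2,\dots$. Given the functions at deeper levels, the ordered products $M_v(z)=\prod_aM_{v_a}(H_{l,a}(z))$ are pairwise independent as $z$ varies, and have mean $\prod_aP_{v_a}$. Each entry of their average therefore has variance at most $2^{-n}$. In the maximum row sum norm,

$$\mathrm E\Big\|P_v-\prod_aP_{v_a}\Big\|\le Q^22^{-n/2}.$$

Stochastic matrices have norm one, so these errors add over the nodes. The output under the generator is thus within $D^{O(1)}Q^22^{-n/2}$, in total variation, of the output under independent seeds. This is at most $\epsilon^2$ for some $n=O(\log D)$, which we also take large enough to hold a seed.

The generator takes $O(1/\epsilon)$ words. An update evaluates $h$, $h'$, then $d$ of the functions $H_{l,a}$, then the function of its cell. It computes $\tilde\xi_i$ and changes nine counters, all in constant time. Combining the couplings of the four steps proves the lemma. ∎
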